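\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\DeclareMathOperator{\dive}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\ee}{\varepsilon}
\newcommand{\n}{\nabla}
\newcommand{\pt}{\partial_t}
\newcommand{\pta}{\partial_\tau}
\newcommand{\px}{\partial_\xi}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cY}{\mathcal Y}
\newcommand{\tW}{\widetilde W}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\tX}{\widetilde X}
\newcommand{\bE}{\overline E}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmq}[thm]{Remark}

\begin{document}
\title[Blow-up from small data in the $L^p$ framework]{Blow-up from small data for the compressible Navier--Stokes system in the $L^p$ framework}
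\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Global existence theorems for viscous systems of conservation laws in $L^p$ spaces carry a separate assumption on the low frequencies. We prove that without such an assumption small solutions may blow up. For the three-dimensional barotropic Navier--Stokes system of a monatomic or diatomic gas, we construct compactly supported perturbations of the state of rest which are arbitrarily small in $W^{k,p}$, for all $k$ and all $5<p\le\infty$, and whose density becomes infinite in finite time. The same data are arbitrarily small in $\dot B^{3/p}_{p,1}\cap\dot B^{3/p+1}_{p,1}$ for every $p>2$. The main step is the construction of a smooth solution of the Euler equations which comes from a constant state at $t=-\infty$ and ends in a self-similar implosion without forming a shock.
\end{abstract}
\maketitle

\section{Introduction}
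We consider the barotropic Navier--Stokes system in $\R^3$,
\begin{equation}\tag{\textbf{NS}}\label{NS}
\begin{cases}
\pt\rho+\dive(\rho u)=0,\\
\rho(\pt u+u\cdot\n u)+\n(\rho^\gamma/\gamma)=\nu_1\Delta u+\nu_2\n\dive u,
\end{cases}
\end{equation}
with constant coefficients such that $\nu_1>0$ and $\nu:=\nu_1+\nu_2>0$, and with data close to the equilibrium $(\rho,u)=(1,0)$. This is the model case of a partially diffusive system satisfying the Shizuta--Kawashima condition.

Small perturbations in $H^3$ give global smooth solutions, by the work of Matsumura and Nishida \cite{MN}. Kawashima \cite{Ka} extended this to general systems, and Danchin \cite{Da} reached critical regularity. Since then, much effort has gone into replacing $L^2$ by $L^p$ with $p>2$. For the high frequencies this was done in \cite{CD,CMZ,Ha} for \eqref{NS}, and recently by Adogbo \cite{Ad}, following \cite{AD}, for a class of partially diffusive systems. In dimension three, the first theorem of \cite{Ad} requires that, for some $p\in[2,4]$,
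\begin{equation}\label{small}
\|(\rho_0-1,u_0)\|^{\rm low}_{\dot B^{1/2}_{2,1}}+\|\rho_0-1\|^{\rm high}_{\dot B^{3/p+1}_{p,1}}+\|u_0\|^{\rm high}_{\dot B^{3/p}_{p,1}}\ll1 .
\end{equation}
Its second theorem allows any $p\ge2$, under a further $L^2$-type condition. In \cite{GSY,CG} the low frequencies are measured in $L^q$, at the price of a lower regularity index. For instance, \cite[Theorem 1.1]{GSY} gives global existence for data that are small in $W^{2,p}$ with $2\le p<7/3$.

The reason given for these restrictions is linear. The acoustic group is unbounded on $L^p$ for $p\ne2$ \cite{Br}, and viscosity does not restore bounds that are uniform in time \cite{HZ}. This leaves open the nonlinear question: \emph{does a perturbation that is small in $W^{k,p}$, or in $C^k$, always generate a global smooth solution?} We show that it does not when $p>5$.

Smooth solutions of \eqref{NS} with \emph{large} data can blow up. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS1,MRRS2} found smooth self-similar implosions of the Euler equations and proved that some of them survive viscosity. The case $\gamma=7/5$, with constant density at infinity, is treated in \cite{BCG}, nonradial data in \cite{CGSS}, the case $\gamma=5/3$ in \cite{SWWZ}, and heat conduction in \cite{GH}. These solutions start close to the collapsing profile, with a large density contrast that no scaling removes. We prove that such an implosion can be reached from an arbitrarily weak sound wave. The difficulty is that a converging wave tends to break into a shock, or to be damped, before it focuses. In the opposite direction of time, our problem is related to the small global rarefactive solutions of \cite{ASY}. Here, however, the flow has to be followed from infinite amplitude down to zero.

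\section{Hypotheses, methods and main results}
\subsection{Reduction of the problem}
All our solutions are radial: $\rho$ depends only on $t$ and $r=|x|$, and $u$ is a function of $(t,r)$ times $x/r$. We use the same letter for a radial field and its radial component. The viscous force is then $\nu\Delta u$. Set
\[
\alpha=\frac{\gamma-1}2,\qquad h=\frac{\rho^\alpha}\alpha,\qquad V=(u,h),\qquad m(h)=(\alpha h)^{-1/\alpha}.
\]
System \eqref{NS} becomes
\begin{equation}\label{Enu}
\pt V+B(V,\n V)=\nu\,\bigl(m(h)\Delta u,\,0\bigr),
\end{equation}
where
\[
B(V,\n V')=(u\cdot\n u'+\alpha h\n h',\ u\cdot\n h'+\alpha h\dive u')=\sum_jA_j(V)\partial_jV'.
\]
The matrices $A_j(V)$ are symmetric and linear in $V$. The case $\nu=0$ is the Euler system. The scaling
\begin{equation}\label{scaling}
V\mapsto\lambda V(\lambda t/L,x/L)\quad\text{changes $\nu$ into }\lambda^{1+1/\alpha}L\nu .
\end{equation}
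We use the classical local theory for $\nu\ge0$ (see \cite{Ka}). Data that differ from a constant by an $H^\infty$ function, with $\inf h>0$, give a unique smooth solution. It depends continuously on the data and propagates polynomial weights. It can be continued as long as the perturbation is bounded in $H^3$ and $h$ is bounded from below.

\subsection{Imploding profiles}
Let $M_*=\min\bigl(\alpha^{-1/2},(\sqrt3\alpha)^{-1}\bigr)$. The relation
\begin{equation}\label{Mach}
\frac\kappa{1-\kappa}=\frac{2\alpha M}{(1+M)(1+\alpha M)}
\end{equation}
defines an increasing diffeomorphism $M\mapsto\kappa$ from $[0,M_*)$ onto an interval $[0,\kappa_*)$. We make the following hypotheses.
\begin{itemize}
\item[(\textbf{H1})] We have $1<\gamma\le3$. There are $\kappa_0\in(0,\kappa_*)$ and a smooth radial pair $\cV=(\cU,\cH)$ such that, with $\beta_0=1-\kappa_0$,
\[
V_*(t,x)=|t|^{-\kappa_0}\cV(x/|t|^{\beta_0})
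\]
solves the Euler system for $t<0$. Moreover $\cH\ge c\langle y\rangle^{-\kappa_0/\beta_0}$ and $|\n^j\cV|\le C_j\langle y\rangle^{-\kappa_0/\beta_0-j}$ for all $j\ge0$.
\item[(\textbf{H2})] For some $c_*>0$, we have $\beta_0+\min(\cU',\cU/|y|)-\alpha|\cH'|\ge c_*$ everywhere.
\item[(\textbf{H3})] The number $\mu_0:=\frac12(\kappa_0/\alpha+2\kappa_0-1)$ is positive.
\end{itemize}
These are the hypotheses of \cite[Theorem 1.3]{CGSS}, whose exponent is $1/\beta_0$ and whose profile is $\cV/\beta_0$. They are invariant under the dilations $\cV\mapsto\lambda\cV(\cdot/\lambda)$. By \eqref{Mach}, $2\mu_0<1$.

\emph{Profiles satisfying} (\textbf{H1})--(\textbf{H3}) \emph{exist for $\gamma=7/5$ and for $\gamma=5/3$.} For the first value see \cite{BCG} and \cite[Section 1.3]{CGSS}, and for the second see \cite[Theorem 1.1]{SWWZ}. They also exist for almost every $\gamma<1+2/\sqrt3$, see \cite{MRRS1} and \cite[Section 1.3]{CGSS}. These existence results, which are partly computer-assisted, are all that we take from the theory of implosion without proof.

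\subsection{Main results}
\begin{thm}\label{thm:NS}
Assume {\rm(\textbf{H1})--(\textbf{H3})}; for example, let $\gamma=7/5$ or $\gamma=5/3$. Fix the viscosities. There is a sequence of radial data $(\rho_0^j,u_0^j)$, with $(\rho_0^j-1,u_0^j)\in C_c^\infty(\R^3)$, that has the following properties.
\begin{enumerate}
\item $(\rho_0^j-1,u_0^j)\to0$ in $W^{k,p}(\R^3)$ for all $k\ge0$ and all $5<p\le\infty$.
\item $(\rho_0^j-1,u_0^j)\to0$ in $\dot B^s_{p,1}(\R^3)$ for all $2\le p\le\infty$ and all $s>\max(0,\frac5p-1)$.
\item The solution $V^j$ of \eqref{NS} is smooth on $[0,T_j)\times\R^3$ for some finite $T_j$. As $t\to T_j$, the function $(T_j-t)^{\kappa_0}V^j(t,(T_j-t)^{\beta_0}y)$ converges locally uniformly in $y$ to a dilate of $\cV$. In particular $\rho^j(t,0)\to\infty$ and $\|u^j(t)\|_{L^\infty}\to\infty$.
\end{enumerate}
\end{thm}

\begin{rmq}
For $2<p<\infty$, the indices $s=3/p$ and $s=3/p+1$ are allowed in (2). So the low-frequency norm in \eqref{small} cannot be replaced by the norms used for the high frequencies, however close $p$ is to $2$. By (1), for $p>5$ there is no small-data global existence theorem in any space $W^{k,p}$ or $B^s_{p,r}$ for the class of systems considered in \cite{Ka,AD,Ad}.
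\end{rmq}

\begin{rmq}
The exponent $5$ is the threshold for linear focusing. For $2\le p<\infty$, the low-frequency part of the Green matrix has $L^{p'}$ norm $O(t^{(p-5)/(2p)})$ for large $t$, see \cite{HZ}. Thus for $p\le5$ the linear evolution of small $W^{k,p}$ data stays uniformly small. We do not decide the nonlinear problem for $7/3\le p\le5$. Nor do we claim that the blow-up is generic; on the instability of implosions see \cite{CRS}.
\end{rmq}

The inviscid construction behind Theorem \ref{thm:NS} gives the following statement.

\begin{thm}\label{thm:E}
Assume {\rm(\textbf{H1})--(\textbf{H2})}. The Euler system has a smooth radial solution on $(-\infty,0)\times\R^3$ which coincides near $(t,x)=(0,0)$ with a dilate of $V_*$ and satisfies, for some $\ee>0$,
\[
|\rho(t,x)-1|+|u(t,x)|\le C(|t|+|x|)^{-\ee}\qquad\text{for }t\le-1 .
\]
There is also a sequence of $C_c^\infty$ perturbations of $(1,0)$, tending to $0$ in $W^{k,p}$ for all $k$ and all $p>2$, for which the first singularity is an exactly self-similar implosion.
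\end{thm}

\subsection{Method and notation}
In Section \ref{sec:euler} we reverse time and lower the similarity exponent slowly from $\kappa_0$ to $0$. Only special exponents carry a smooth profile, but we do not need smooth profiles along the way. Inside the sonic cone we solve from the axis, with the radius as evolution variable. Outside it we solve backward in time. In a thin layer around the cone we solve a boundary value problem, whose boundary condition keeps the outgoing wave rarefactive and so prevents shocks.

The exchange of the roles of time and space \cite{Li} and quasi-static deformation \cite{CT} are ideas from control theory. The Riccati equation for the gradient goes back to Lax \cite{Lax}.

Section \ref{sec:local} proves that the implosion is stable up to finitely many directions. The scheme, with weighted high-order estimates and a topological selection, is that of \cite{MRRS2,BCG,CGSS}. We give a proof because we need a general exterior and a quantitative form. Section \ref{sec:proof} shows that a viscosity slightly smaller than $1/T$ is negligible over the time $T$ taken by the wave to converge. This is where the exponent $5$ appears.

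We denote by $\chi$ a smooth nonincreasing function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. We set $k_\pm=(1\pm\alpha)/2\ge0$ and $S=t\pt+x\cdot\n$.

\section{Connecting the equilibrium to an implosion}\label{sec:euler}
\begin{propo}\label{prop:E}
Assume {\rm(\textbf{H1})--(\textbf{H2})}. There is $r_0>0$ such that the following holds for every small $t_0>0$. For each large integer $n$, set $T=e^{n^2}$. There are a smooth radial Euler solution $E=(u_E,h_E)$ on $[-T,0)\times\R^3$ and a constant $\bE=(0,\bar h)$ such that $E-\bE$ has bounded support and, with constants independent of $n$:
\begin{itemize}
\item[(a)] $h_E\ge c$. For $|t|\le t_0$, we have $E=V_*$ if $|x|\le r_0$, and $|\n^jE|\le C_j|x|^{-j}$ for all $j\ge0$ if $|x|\ge r_0$.
\item[(b)] For $|t|\ge t_0$, we have $|E|\le C$ and $|\n E|\le C/(|t|\log(2+|t|))$.
\item[(c)] $\|S^i(E-\bE)(-t_0)\|_{H^k}\le C_ke^{3n/2}$ for $i=0,1$ and all $k$.
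\item[(d)] $E=\bE$ if $|t|\ge Ce^n$ and $|x|\le c|t|$.
\end{itemize}
\end{propo}

In this section we reverse time by $(u,h)(t)\mapsto(-u,h)(-t)$ and work with $t>0$.

\subsection{Modulated self-similar variables}
The radial Euler system reads
\[
\bigl(\pt+(u\pm\alpha h)\partial_r\bigr)(h\pm u)=-2\alpha hu/r .
\]
Given a smooth function $\kappa(\tau)\in[0,\kappa_0]$, put $\beta=1-\kappa$ and
\[
\tau=\log t,\quad R(t)=t\exp\Bigl(-\int_0^\tau\kappa\Bigr),\quad\xi=\frac rR,\quad(h+u,h-u)=\frac Rt\,X,\quad X=(W,Z).
\]
Let $U=(W-Z)/2$, $\Sigma=\alpha(W+Z)/2$, $D_\pm=U\pm\Sigma-\beta\xi$ and $L_\pm=\pta+D_\pm\px$. The system becomes
\begin{equation}\label{WZ}
L_+W=Q_+:=\kappa W-\frac{2\Sigma U}\xi,\qquad L_-Z=Q_-:=\kappa Z-\frac{2\Sigma U}\xi .
\end{equation}
We write $w,z,v,\sigma,d_\pm,q_\pm$ for the quotients of $W,Z,U,\Sigma,D_\pm,Q_\pm$ by $\xi$. In particular,
\[
d_+=k_+w-k_-z-\beta,\qquad q_+=\kappa w-\tfrac\alpha2(w^2-z^2).
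\]
Differentiating the first equation, we find that $A:=\xi\px W$ satisfies
\begin{equation}\label{Ric}
L_+A=-\frac{k_+}\xi A^2+\bigl(\kappa+k_-\px Z+(1-\alpha)v\bigr)A+\xi\Phi,\qquad\Phi:=\alpha z\,\px Z+2\sigma v .
\end{equation}

For $\kappa\in[0,\kappa_0]$ and $M$ given by \eqref{Mach}, the \emph{sonic point} $P(\kappa)=(w_s,z_s)$ is defined by $\sigma_s=\beta/(1+M)$ and $v_s=M\sigma_s$. It solves $d_+=q_+=0$, it is smooth in $\kappa$, and $P(0)=(1/\alpha,1/\alpha)$. From $\kappa w_s=2\sigma_sv_s$ and $M<M_*$ we get
\begin{equation}\label{signs}
\begin{gathered}
\kappa\le\frac{\alpha w_s}2,\qquad g_s:=z_s-\frac{\kappa v_s}{\sigma_s}=\frac{\sigma_s^2/\alpha^2-3v_s^2}{w_s}>0,\\
\Delta_s:=k_+\alpha z_s-k_-(\alpha w_s-\kappa)=\frac{\sigma_s^2-\alpha v_s^2}{w_s}>0 .
\end{gathered}
\end{equation}

For constant $\kappa$, the stationary solutions of \eqref{WZ} are the self-similar flows. They are described by the planar system
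\begin{equation}\label{planar}
\xi w'=-w+q_+/d_+,\qquad\xi z'=-z+q_-/d_- .
\end{equation}
We call $(\kappa,w,z)$ \emph{escaping} if, as $\xi$ increases to $\infty$, the solution of \eqref{planar} through $(w,z)$ stays in $\{\sigma>0,\ d_+<0\}$ and tends to $0$. The next two lemmas are proved in Appendix \ref{app:ode}.

\begin{lem}\label{lem:in}
There are stationary solutions $X_\kappa=(W_\kappa,Z_\kappa)$, smooth in $(\kappa,\xi)\in[0,\kappa_0]\times[0,1)$, with $U(0)=0$, $D_-<0<D_+$ and $X_0\equiv P(0)$, such that
\[
\lim_{\xi\to1}\ \sup_{0<\kappa\le\kappa_0}\frac{|X_\kappa(\xi)-P(\kappa)|}\kappa=0,\qquad c(\xi)\,\kappa\le W_\kappa'(\xi)\le C\quad\text{for }\tfrac12\le\xi<1,
\]
where $c(\xi)>0$. After a dilation of $\cV$, the profile $X_*:=(\cH-\cU,\cH+\cU)$ coincides with $X_{\kappa_0}$ on $[0,1)$. Near $\xi=1$ it satisfies $W'=a_0(z)$ for a smooth positive function $a_0$.
\end{lem}

We fix this dilation from now on.

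\begin{lem}\label{lem:out}
\begin{enumerate}
\item The escaping states form an open set. The corresponding self-similar flows extend smoothly, with $h>0$, to $\{t=0,\ r>0\}$.
\item For $a$ in a bounded subset of $[0,\infty)$, the curve $q_+=ad_+$ is near $P(\kappa)$ a smooth graph $w=\psi(\kappa,a,z)$. On this graph, $d_+/(z-z_s)$ lies between two positive constants.
\item For every small $\delta>0$ there is $\theta>0$ with the following property. If
\begin{equation}\label{zrange}
g_s\delta/2\le z_s-z\le2g_s\delta ,
\end{equation}
then $(\kappa,\psi(\kappa,a,z),z)$ is escaping for $0\le a\le\theta\kappa$. When $\kappa=\kappa_0$, it is escaping for $0\le a\le a_0(z)$.
\end{enumerate}
\end{lem}

\subsection{Choice of the parameters}
We first take $\delta$ small and set $\xi_2=1+\delta$. We take $\theta$ from Lemma \ref{lem:out}, with $\theta\kappa_0\le\inf a_0$. By Lemma \ref{lem:in} we can choose $\xi_1\in(1-\delta^2,1)$ such that
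\begin{equation}\label{xi1}
|X_\kappa(\xi_1)-P(\kappa)|\le\delta^2\kappa\qquad\text{for all }\kappa\in[0,\kappa_0].
\end{equation}
Next we take $\ee$ small, and finally $n$ large; the value $n=\infty$ is allowed. Define
\[
\omega(\tau)=\kappa_0\exp\Bigl(-\ee\int_0^\tau(1-\chi)\Bigr),\qquad\kappa(\tau)=\omega(\tau)\chi(\tau-n).
\]
Thus $\kappa=\kappa_0$ for $\tau\le0$, and $\kappa=0$ for $\tau\ge n+1$. For $j\ge1$ we have $|\kappa^{(j)}|\le C_j\ee\omega$ if $\tau\le n$, and $|\kappa^{(j)}|\le C_j\omega$ everywhere. We require $\omega(n/2)\le\ee$. As $t\to\infty$, the ratio $R/t$ decreases to a limit $\bar c$, which is bounded from below independently of $n$. We put $\bar h=\bar c/\alpha$.

\subsection{The interior region}
\begin{lem}\label{lem:axis}
System \eqref{WZ} has a solution on $\R\times[0,\xi_1]$ that defines a smooth radial flow. For some $L=L(\delta)$, it equals $X_{\kappa(\tau)}$ if $\tau\le-L$ or $\tau\ge n+L$. For all $j\ge0$,
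\begin{equation}\label{inner}
|\partial_{\tau,\xi}^j(X-X_{\kappa(\tau)})|\le
\begin{cases}C_{j,\delta}\,\ee\,\omega(\tau)&\text{if }\tau\le n-L,\\ C_{j,\delta}\,\omega(\tau)&\text{for all }\tau.\end{cases}
\end{equation}
\end{lem}

\begin{proof}
Write \eqref{WZ} as $\xi\px X+\xi\mathsf D\pta X=\mathcal F(\kappa,\xi,X)$, with $\mathsf D={\rm diag}(1/D_+,1/D_-)$. The function $\mathcal F$ is smooth up to $\xi=0$. It vanishes when $\xi=0$ and $U=0$, and there its differential in $X$ is $-\mathsf N$, where
\[
\mathsf N=\begin{pmatrix}1&-1\\-1&1\end{pmatrix}\ge0 .
\]
Put $g_0(\kappa)=-(1+\mathsf N)^{-1}(\mathsf D\,\partial_\kappa X_\kappa)|_{\xi=0}$ and $X=X_\kappa+\xi(\kappa'g_0+g)$. We obtain the problem
\begin{equation}\label{fuchs}
\px g+\frac{1+\mathsf N}\xi\,g+\mathsf D\pta g=\mathcal F_1(\kappa,\kappa',\kappa'',\xi,g),\qquad g|_{\xi=0}=0,
\end{equation}
where $\mathcal F_1$ is smooth and vanishes when $\kappa'$, $\kappa''$ and $g$ do.

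This is a symmetric hyperbolic system with evolution variable $\xi$. Its only singular term is linear, commutes with $\pta$ and has the dissipative sign, so it can be dropped from all energy estimates. Replace $1/\xi$ by $1/(\xi+\lambda)$. The usual $H^k$ estimates on the trapezoids $|\tau-\tau_*|\le1+C_\delta(\xi_1-\xi)$ are uniform in $\lambda>0$. Since the derivatives of $\kappa$ are small, the solution exists up to $\xi_1$. Letting $\lambda\to0$, we get a solution of \eqref{fuchs} whose $\tau$-derivatives at $\tau_*$ are bounded linearly by finitely many derivatives of $\kappa'$ on the base of the trapezoid.

The $\xi$-derivatives are then continuous up to $\xi=0$ and obey the same bounds. This follows by induction from \eqref{fuchs} and
\[
\frac{g(\xi)}\xi=\int_0^1\lambda^{1+\mathsf N}(\mathcal F_1-\mathsf D\pta g)(\lambda\xi)\,d\lambda .
\]
Finally, $j+\mathsf N$ is invertible for $j\ge1$, so the Taylor series of $X$ at $\xi=0$ is determined by $X(\cdot,0)$. Since \eqref{WZ} is invariant under $(\xi,W,Z)\mapsto(-\xi,Z,W)$, the series of $U$ is odd and that of $\Sigma$ is even. Hence the flow is smooth in $x\in\R^3$.
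\end{proof}

\subsection{The sonic layer}
In the strip $\xi_1\le\xi\le\xi_2$ we solve \eqref{WZ} with the following boundary conditions. At $\xi_1$, both $W$ and $Z$ are given by Lemma \ref{lem:axis}. At $\xi_2$ we impose
\begin{equation}\label{BC}
w=\psi(\kappa,a,z),\qquad a=\chi(1+\ee\tau)\,a_0(z)+\bigl(1-\chi(1+\ee\tau)\bigr)\theta\kappa .
\end{equation}
Note that $\theta\kappa\le a\le C\kappa$. The profile $X_*$ solves this problem for $\tau\le-1/\ee$, and we continue it.

\begin{lem}\label{lem:layer}
The solution continues smoothly up to $\tau=n^2+2$. On $\xi=\xi_2$ it satisfies \eqref{zrange} and $|\pta X|\le C_\delta\ee$. With constants that depend on $\delta$ and $\ee$ but not on $n$,
\begin{gather}
|X-P(0)|+|\pta X|\le C\omega,\qquad|\px X|\le C/\tau\qquad(\tau\ge1),\label{layer1}\\
\bigl|\pta^j\bigl(X(\tau,\xi_2)-P(0)\bigr)\bigr|\le C_j\min\bigl(1,e^{-\frac74(\tau-n)}\bigr)\qquad(j\ge0).\label{layer2}
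\end{gather}
\end{lem}

\begin{proof}
Set $\tX=(\tW,\tZ)=X-P(\kappa)$.

\smallskip\noindent\textbf{Step 1: A mixed problem.}
Let $\Lambda=1/\min_\kappa\sigma_s$, and use $\vartheta=\tau+\Lambda(\xi-1)$ as time. In the variables $(\vartheta,\xi)$ we have $L_\pm=(1+\Lambda D_\pm)\partial_\vartheta+D_\pm\px$. If $\tX$ and $\delta$ are small, then $1+\Lambda D_+\ge1/2$ and $1+\Lambda D_-\le-1/2$. So $Z$ travels to the right.

We fix $c_0$ small and $M_0$ large, before $\delta$. We assume that for $\vartheta\le\vartheta_*$, where $\vartheta_*\le n^2+3$,
\begin{equation}\label{boot}
|\tX|\le c_0,\qquad-c_0\le A\le M_0,\qquad|\px Z|\le M_0,\qquad\eqref{zrange}\text{ holds at }\xi_2 .
\end{equation}
Here and below, $\px$ is taken at fixed $\tau$. The profile $X_*$ satisfies \eqref{boot} strictly. We have $D_+\ge c_\delta$ at $\xi_1$ by Lemmas \ref{lem:in} and \ref{lem:axis}, and $D_+\le-c\delta$ at $\xi_2$ by Lemma \ref{lem:out}(2). Thus $W$ enters through both sides and $Z$ through the left side.

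We therefore have a classical noncharacteristic mixed problem for a strictly hyperbolic $2\times2$ system. Its solution stays smooth as long as its $C^1$ norm is bounded \cite{LY}. It suffices to improve \eqref{boot}.

\smallskip\noindent\textbf{Step 2: Estimates for $\tX$ and $\pta X$.}
Let $[f]=\sup_{\vartheta\le\vartheta_*}|f|/\omega$. Put $\mathfrak e=C_\delta\ee$ if $\vartheta_*\le n-L-1$, and $\mathfrak e=C_\delta$ otherwise. In this step, $C$ does not depend on $\delta$. Since $q_+$ vanishes at $P(\kappa)$ and $v_s=O(\kappa)$, we get from \eqref{signs}
\[
Q_+=-b\,\tW+O(|\tZ|+\delta\kappa)\quad\text{with }b\ge\alpha w_s/4,\qquad Q_-=-2\kappa v_s+O(|\tX|+\delta\kappa).
\]
At $\xi_2$ we have $Q_+=aD_+$ and $D_+=k_+\tW+O(|\tZ|+\delta)$, so that $|\tW|\le C(|\tZ|+\delta\kappa)$. At $\xi_1$ we use \eqref{xi1} and \eqref{inner}.

We integrate along characteristics. For $W$, the damping $b$ dominates $|\omega'|/\omega\le\ee$. For $Z$, the characteristics have length $O(\delta)$. This gives
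\[
[\tW]\le C([\tZ]+\delta+\mathfrak e),\qquad[\tZ]\le C(\delta[\tX]+\delta+\mathfrak e).
\]
The $\tau$-derivatives satisfy
\begin{align*}
L_+\pta W&=(\kappa-\alpha w-k_+\px W)\pta W+(\alpha z+k_-\px W)\pta Z+\kappa'(W-A),\\
L_-\pta Z&=O(|\pta X|+|\kappa'|).
\end{align*}
The coefficient of $\pta W$ is at most $-\alpha w_s/4$, because $A\ge-c_0$. Differentiating \eqref{BC} gives $|\pta W|\le C(|\pta Z|+\mathfrak e\omega)$ at $\xi_2$. Hence
\[
[\pta W]\le C([\pta Z]+\mathfrak e),\qquad[\pta Z]\le C(\delta[\pta X]+\mathfrak e).
\]
For small $\delta$ we conclude, using also $\px Z=(Q_--\pta Z)/D_-$, that
\begin{equation}\label{step2}
|\tX|+\Bigl|\px Z-\frac{\kappa v_s}{\sigma_s}\Bigr|\le C(\delta+\mathfrak e)\omega,\qquad|\pta X|\le C\mathfrak e\omega .
\end{equation}
At a given point we may take $\vartheta_*=\vartheta$, and then $\mathfrak e\omega\le C_\delta\ee\le\delta^2$ in both cases. This improves the bounds on $\tX$ and $\px Z$ in \eqref{boot}.

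Moreover $\xi\px z=\px Z-z=-g_s+O(\delta)$, and $z=z_s+O(\delta^2)$ at $\xi_1$. Hence $z=z_s-g_s\delta+O(\delta^2)$ at $\xi_2$, which improves \eqref{zrange}.

\smallskip\noindent\textbf{Step 3: No shock forms.}
Suppose first that $\vartheta\le n-L-1$, so that $\kappa=\omega$. By \eqref{step2},
\[
\Phi\ge\kappa w_s-C(\delta+\mathfrak e)\kappa>0 .
\]
At $\xi_1$ we have $\px W\ge(c(\xi_1)-C_\delta\ee)\kappa>0$. At $\xi_2$ we have
\[
\px W=a-\pta W/D_+\ge(\theta-C_\delta\ee)\kappa>0 .
\]
Since $A>0$ for $X_*$, Equation \eqref{Ric} shows that $A$ stays positive.

For all $\vartheta\le\vartheta_*$, the boundary values of $A$ and the coefficients of \eqref{Ric} are bounded independently of $M_0$ and $\delta$, by Lemma \ref{lem:in} and \eqref{step2}. The quadratic term then gives $A\le M_0/2$, if $M_0$ was chosen large enough.

We now let constants depend on $\delta$ and $\ee$. By \eqref{Ric} and \eqref{step2},
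\begin{equation}\label{Ric2}
L_+A=-k_+A^2/\xi+O(\omega),\qquad A=O(\omega)\ \text{ at }\xi_1\text{ and }\xi_2 .
\end{equation}
Start from $\vartheta=n-L-1$, where $A\ge0$, and let $A_-$ be the supremum of the negative part of $A$ up to time $\vartheta_*$. Then $A_-\le C\omega(n)+Cn^2A_-^2$. Since $n^2\omega(n)\to0$, a continuity argument gives $A_-\le2C\omega(n)$ for large $n$. This closes \eqref{boot}.

Finally, $\omega$ decays exponentially, so $C/\tau$ is a supersolution of \eqref{Ric2} on $\tau\ge1$ for large $C$. This proves \eqref{layer1}.

\smallskip\noindent\textbf{Step 4: Higher derivatives of the trace.}
Put $Z_j=L_+^jZ$. We have $\px=(L_+-L_-)/(2\Sigma)$, hence
\[
[L_-,L_+]=\Upsilon(L_+-L_-),\qquad\Upsilon=\frac{L_-D_+-L_+D_-}{2\Sigma}.
\]
The quantities $\px Z$, $L_+W$, $L_+A$ and $\Upsilon$ are smooth functions of $(\kappa,\kappa',\xi,W,A,Z_0,Z_1)$. Since
\[
L_-Z_{j+1}=L_+(L_-Z_j)+\Upsilon(Z_{j+1}-L_-Z_j),
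\]
induction shows that $L_-Z_j$ is a smooth function of $(\xi,W,A,Z_0,\dots,Z_j)$ and of $\kappa$ and its derivatives. For $j\ge2$ it is affine in $Z_j$.

We know that $W$, $A$, $Z_0$ and $Z_1$ are bounded. The solution is smooth across the noncharacteristic line $\xi=\xi_1$, where each $Z_j$ is bounded by \eqref{inner}. Integrating along $L_-$, we bound all the $Z_j$ successively.

On $\xi=\xi_2$, we use \eqref{WZ} to eliminate $\xi$-derivatives. Then $Z_j$ equals $(1-D_+/D_-)^j\pta^jZ$ plus terms involving $\tau$-derivatives of $X$ of lower order. Together with \eqref{BC}, this bounds $\pta^jX(\cdot,\xi_2)$ for every $j$.

\smallskip\noindent\textbf{Step 5: Decay of the trace.}
Let $\vartheta\ge n+L+1$. Then $\kappa=0$, $\tX=0$ at $\xi_1$, and $\tW=\tZ$ at $\xi_2$. Also $Q_\pm=-\sigma(\tW-\tZ)$, and $\tX$ and $\px X$ tend to $0$ as $n\to\infty$. So $|D_+|\le2\delta$ and, with $C$ independent of $\delta$,
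\begin{align*}
\pta|\tW|+\px(D_+|\tW|)&\le-(2-C\delta)|\tW|+C|\tZ|,\\
-\pta|\tZ|+\px(|D_-||\tZ|)&\le C|\tX| .
\end{align*}
Multiply the second inequality by $\sqrt\delta\,e^{-(\xi-1)/\delta}$, add the first, and integrate at fixed $\vartheta$. The weight produces a damping $c\delta^{-1/2}|\tZ|$. At $\xi_2$, the outflow $c\sqrt\delta|\tZ|$ dominates the inflow $2\delta|\tW|$. Therefore, for small $\delta$, the functional
\[
\mathcal J(\vartheta)=\int_{\xi_1}^{\xi_2}\Bigl((1+\Lambda D_+)|\tW|+\sqrt\delta\,e^{-(\xi-1)/\delta}|1+\Lambda D_-|\,|\tZ|\Bigr)d\xi
\]
satisfies $\mathcal J'+\frac{15}8\mathcal J+c\sqrt\delta\,|\tX|_{\xi=\xi_2}\le0$. Hence
\[
\int_n^{n^2+2}e^{\frac{15}8(\tau-n)}|X(\tau,\xi_2)-P(0)|\,d\tau\le C .
\]
Interpolating on unit intervals with the bounds of Step 4 gives \eqref{layer2}.
\end{proof}

\subsection{The exterior region}
We complete the proof of Proposition \ref{prop:E}. On the curve $r=\xi_2R(t)$ we prescribe the Cauchy data
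\[
X^\flat(\tau)=P(0)+\chi(\tau-n^2-1)\bigl(X(\tau,\xi_2)-P(0)\bigr),\qquad\tau\in\R .
\]
By Lemmas \ref{lem:out} and \ref{lem:layer}, the state $(\kappa,X^\flat/\xi_2)$ stays in a compact set of escaping states that does not depend on $\ee$ or $n$. Moreover $|\kappa'|+|\pta X^\flat|\le C_\delta\ee$.

Fix $\tau_*$, and take $e^{\tau_*}$ and $R(e^{\tau_*})$ as units of time and length. Consider the self-similar flow with exponent $\kappa(\tau_*)$ and value $X^\flat(\tau_*)$ at $\xi_2$. It is smooth, with $h>0$, in $\{t\ge0,\ r>0,\ r\ge\xi_2t^\beta\}$, and there $d_-<d_+\le-c_\delta$. So the two forward characteristics from any point of this set with $1/2\le r\le2$ cross the curve $\xi=\xi_2$ transversally. They do so within a window $|\tau-\tau_*|\le L'$, where $L'$ depends only on the compact set.

On a slightly larger window, our curve and data are $O(\ee)$-close in $C^1$ to those of this flow. For small $\ee$, the continuous dependence of classical solutions on compact domains of determinacy gives a solution of our backward Cauchy problem down to $t=0$. It covers the points with $1/2\le r\le2$. Its $C^1$ norm and the lower bound on $h$ are uniform in $\tau_*$ and $n$. By \eqref{layer2}, so are its $C^j$ norms.

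These local solutions agree by uniqueness. They match the layer solution smoothly for $t\le T$, because the curve is noncharacteristic. We have thus defined $E$ on $(0,T]\times\R^3$.

By uniqueness again, $E$ is the self-similar flow $X_*$ when $t$ and $r$ are small. For $t\ge1$ we have $R(t)\simeq t$. Comparing with the constant state in each window, and using \eqref{layer1} and \eqref{layer2}, we get for $r\ge\max(1,\xi_2R(t))$
\begin{equation}\label{outer}
|E-\bE|+r|\n E|\le Cr^{-\ee},\qquad r^j|\n^j(E-\bE)|\le C_j\min\bigl(1,(e^n/r)^{7/4}\bigr).
\end{equation}
For finite $n$ we also have $E=\bE$ when $r\ge CT$. This gives (a) and (c). Property (b) follows from \eqref{inner}, \eqref{layer1} and \eqref{outer}, since $X_\kappa-P(0)=O(\kappa)$ in $C^1([0,\xi_1])$. Property (d) follows from Lemma \ref{lem:axis}. \qed

\section{A priori estimates near the singular time}\label{sec:local}
We return to $t<0$, assume (\textbf{H3}), and write $\kappa=\kappa_0$, $\beta=\beta_0$ and $y=x/|t|^\beta$. Fix $R_0\ge1$ such that
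\begin{equation}\label{R0}
|\cU|+\alpha\cH\le\beta|y|/2\qquad\text{for }|y|\ge R_0 .
\end{equation}
Then fix $t_0\le1$ with $4R_0t_0^\beta\le r_0$. If $V$ solves \eqref{Enu}, the perturbation $f=V-E=(f_u,f_h)$ satisfies
\begin{equation}\label{pert}
\mathcal Pf:=\pt f+B(E,\n f)+B(f,\n E)=-B(f,\n f)+\nu\bigl(m(h)\Delta u,0\bigr).
\end{equation}

\begin{propo}\label{prop:select}
For every large integer $K$ there are $\eta_0>0$ and a finite-dimensional normed space $\mathbb X$ of radial $C_c^\infty$ pairs, both independent of $n$, with the following property. Let $0<\eta\le\eta_0$ and $0\le\nu\le\eta^{3/2}$. Let $\Psi$ map the ball $\{e\in\mathbb X:|e|\le\eta\}$ into radial $H^\infty$ pairs, continuously in $H^K$, with
\[
\|\Psi(e)-e\|_{H^K}\le\eta^{3/2}.
\]
Then, for some $e$, the solution of \eqref{Enu} with $V(-t_0)=E(-t_0)+\Psi(e)$ is smooth on $[-t_0,0)$, and $|t|^\kappa V(t,|t|^\beta y)\to\cV(y)$ locally uniformly as $t\to0$.
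\end{propo}

\subsection{Weighted energy estimates}
Let $\phi>0$ be smooth, with $\phi(\varrho)=1$ for $\varrho\le2R_0$ and $\phi(\varrho)=\varrho$ for $\varrho\ge3R_0$. Let $\ell(t,x)>0$ be a smooth radial function which equals $|t|^\beta\phi(|y|)$ for $|x|\le r_0$, is independent of $t$ for $|x|\ge r_0$, and is constant for $|x|\ge2r_0$. By (\textbf{H1}) and (a),
\begin{equation}\label{ell}
c|t|^\beta\le\ell\le C,\qquad h_E\simeq\ell^{1-1/\beta},\qquad|\n^jE|\le C_j\ell^{1-1/\beta-j}.
\end{equation}
Let $G=G(|y|)$ be smooth and nondecreasing, with $G=0$ for $|y|\le R_0$ and $G'=|y|^{-1-1/\beta}$ for $|y|\ge2R_0$. It is bounded. For $0<\mu<1$ and a large constant $\Gamma$, put
\begin{gather*}
\varpi_k=\ell^{\,2k-5+2(1-\mu)/\beta}e^{-(k+1)\Gamma G},\\
I_k=\int\varpi_k|\n^kf|^2dx,\qquad J_k=\int\ell^{-1/\beta}\varpi_k|\n^kf|^2dx .
\end{gather*}
Let $I=I_K+C_0I_0$, with $C_0$ large. Interpolation and Sobolev inequalities on balls of radius $c\ell$ give $I\simeq\sum_{k\le K}I_k$, as well as $J_j\le\lambda J_K+C_\lambda J_0$ for $j<K$ and any $\lambda>0$. They also give
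\begin{equation}\label{sob}
|\n^jf|\le CI^{1/2}\ell^{\mu/\beta}\,\ell^{1-1/\beta-j}\qquad(j\le K-2).
\end{equation}
Finally, let $s=\log(t_0/|t|)$, $F(s,y)=|t|^\kappa f(t,x)$ and $\cB=\{|y|<2R_0\}$. Then
\begin{equation}\label{core}
\|F\|_{H^K(\cB)}^2\le C|t|^{2\mu}I .
\end{equation}

\begin{lem}\label{lem:energy}
Let $K$ be large. If $\mathcal Pf=0$, then
\[
I'\le C|t|^{-1-2\mu}\|F\|^2_{L^2(\cB)}+CI .
\]
If $\mu=\mu_0$, $\nu\le1$ and $f$ solves \eqref{pert}, then, as long as $I$ is small enough,
\begin{equation}\label{energy}
I'\le C|t|^{-1-2\mu}\|F\|^2_{L^2(\cB)}+C|t|^{\mu-1}(I+\nu^2).
\end{equation}
\end{lem}

\begin{proof}
\textbf{Step 1: Linear terms.}
Apply $\n^k$ to $\mathcal Pf=0$ and multiply by $2\varpi_k\n^kf$. The leading commutator contributes
\[
-2k\int\varpi_k\sum_{g,i,j}\partial_ig\cdot A_j(\partial_iE)\,\partial_jg,
\]
where $g=(g_u,g_h)$ runs over the components of $\n^{k-1}f$. The sum over $i,j$ equals
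\[
\sum_{i,j}\partial_iu_E^j\,\partial_ig\cdot\partial_jg+\alpha\sum_{i,j}\partial_ih_E\,(\partial_ig_u^j\,\partial_jg_h+\partial_ig_h\,\partial_jg_u^j).
\]
Two integrations by parts replace $\partial_ig_h\,\partial_jg_u^j$ by $\partial_jg_h\,\partial_ig_u^j$, up to terms of lower order. The second sum is then at most $\alpha|\n h_E||\n g|^2$ in modulus. The eigenvalues of $\n u_E$ are $\partial_ru_E$ and $u_E/r$.

Set $\mathcal D\varphi=\pt\varphi+u_E\cdot\n\varphi+\alpha h_E|\n\varphi|$. Using \eqref{ell}, we obtain
\begin{gather*}
I_k'\le\int\Theta_k\varpi_k|\n^kf|^2+C_k\sum_{j<k}(J_jJ_k)^{1/2},\\
\Theta_k=\mathcal D\log\varpi_k+2k\bigl(\alpha|\n h_E|-\min(\partial_ru_E,u_E/r)\bigr)+C\ell^{-1/\beta}.
\end{gather*}
For $|x|\le r_0$, \eqref{R0} gives $\mathcal D(-G)\le-\beta|y|G'/(2|t|)\le0$. This is at most $-c\ell^{-1/\beta}$ when $|y|\ge2R_0$. Also $|\mathcal D(\pm\log\ell)|\le C\ell^{-1/\beta}$, and on $\cB$ we have $\n\ell=0$ and $\pt\log\ell=-\beta/|t|$. With (\textbf{H2}) we get
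\[
\Theta_k\le\begin{cases}(C-2kc_*)\ell^{-1/\beta}&\text{if }|y|\le2R_0,\\(k+1)(C-c\Gamma)\ell^{-1/\beta}&\text{if }|y|\ge2R_0\text{ and }|x|\le r_0,\\C_{k,\Gamma}&\text{if }|x|\ge r_0,\end{cases}
\]
where $C$ and $c$ do not depend on $k$ or $\Gamma$. For large $\Gamma$ and $K$, interpolation gives
\[
I_K'+J_K\le CJ_0+CI_K,\qquad I_0'+J_0\le C|t|^{-1-2\mu}\|F\|_{L^2(\cB)}^2+CI_0 .
\]
The first claim follows if $C_0$ is large.

\smallskip\noindent\textbf{Step 2: Nonlinear and viscous terms.}
In $\n^kB(f,\n f)$ we integrate the top-order term by parts. In every other term, one factor has at most $K-2$ derivatives. By \eqref{sob}, the total contribution is at most
\[
CI^{3/2}\sup\ell^{(\mu-1)/\beta}\le C|t|^{\mu-1}I^{3/2}.
\]

Since $I$ is small, \eqref{sob} gives $h\simeq h_E$. By the definition of $\mu_0$,
\[
m(h)\ell^{-2}\simeq\ell^{(2\mu_0-1)/\beta}\le C|t|^{2\mu_0-1}.
\]
Expand $\nu\n^k\bigl(m(h)\Delta(u_E+f_u)\bigr)$. One integration by parts produces $-2\nu\int\varpi_km|\n^{k+1}f_u|^2$, which absorbs the other occurrences of $\n^{k+1}f_u$ by Young's inequality. By \eqref{ell} and \eqref{sob}, what remains is bounded by
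\[
C\nu|t|^{2\mu_0-1}I+C\nu I^{1/2}\sum_{j=2}^{k+2}\bigl\|\varpi_k^{1/2}m\,\ell^{\,j-k-2}\n^jE\bigr\|_{L^2}.
\]
The function in the last norm is $O(\ell^{(\mu_0-1)/\beta-3/2})$ for $|x|\le r_0$, and $O(|x|^{-2})$ for $|x|\ge r_0$. So this norm is $O(|t|^{\mu_0-1})$, and \eqref{energy} follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:select}}
On $\cB$, Equation \eqref{pert} reads $\partial_sF=\cL F+\mathcal Q$, where
\[
\cL F=-\kappa F-\beta y\cdot\n F-B(\cV,\n F)-B(F,\n\cV).
\]
The term $\mathcal Q$ is the sum of $-B(F,\n F)$ and of a viscous term with coefficient $\nu|t|^{2\mu_0}$. Let $\cY$ be the space of radial pairs in $H^{K-2}(\cB)$. By \eqref{core} with $\mu=\mu_0$, as long as $I$ is small,
\begin{equation}\label{Q}
\|\mathcal Q\|_\cY\le C(I+\nu)e^{-2\mu_0s}.
\end{equation}

By \eqref{R0}, all characteristics leave $\cB$. So the symmetric hyperbolic operator $\cL$ generates, without boundary condition, a continuous semigroup on $L^2(\cB)$ and on $\cY$. Extend the data to $\R^3$, and apply the linear part of Lemma \ref{lem:energy} with $(2\mu_0,K-2)$ in place of $(\mu,K)$. This gives
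\[
\|e^{s\cL}F\|_\cY\le Ce^{-2\mu_0s}\|F\|_\cY+C_s\|F\|_{L^2(\cB)},
\]
with $C$ independent of $s$. The embedding $\cY\subset L^2(\cB)$ is compact. By Nussbaum's formula \cite{Nu}, the essential spectral radius of $e^\cL$ is at most $e^{-2\mu_0}$.

Choose $\mu_1\in(\mu_0,2\mu_0)$ such that $e^\cL$ has no spectrum of modulus $e^{-\mu_1}$. Let $\Pi$ be the spectral projection associated with larger moduli. It has finite rank, and $\|e^{s\cL}(1-\Pi)\|\le Ce^{-\mu_1s}$. The space $\Pi\cY$ has a Euclidean norm for which $\langle(\cL+\mu_1)\mathsf a,\mathsf a\rangle\ge c|\mathsf a|^2$.

By density, there is a space $\mathbb X$ of radial $C_c^\infty$ pairs on which the map $f(-t_0)\mapsto\Pi F(0)$ is an isomorphism onto $\Pi\cY$. We use this map to identify the two spaces and their norms.

Take $f(-t_0)=\Psi(e)$ and $\mathsf a(s)=e^{\mu_1s}\Pi F(s)$. Then $\mathsf a(0)=e+O(\eta^{3/2})$. Suppose that $|\mathsf a|\le2\eta$ and $I\le\eta^{3/2}$ on an interval starting at $s=0$. By \eqref{Q} and Duhamel's formula,
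\begin{equation}\label{modes}
\|F(s)\|_\cY\le C\eta e^{-\mu_1s},\qquad\mathsf a'=(\cL+\mu_1)\mathsf a+O(\eta^{3/2}).
\end{equation}
Since $\mu_1>\mu_0$, Inequality \eqref{energy} gives $I\le C\eta^2$. Hence the solution exists and satisfies $I\le C\eta^2$ as long as $|\mathsf a|\le2\eta$.

Assume that, for every $e$, the norm $|\mathsf a|$ reaches $2\eta$ at a finite first time $s_e$. By \eqref{modes}, $|\mathsf a|$ has a positive derivative whenever $|\mathsf a|\ge\eta/2$. So $s_e$ is continuous in $e$, and $e\mapsto\mathsf a(s_e)$ is a continuous map on the ball that does not vanish. On the sphere $|e|=\eta$, the maps $e\mapsto\mathsf a(\lambda s_e)$, for $0\le\lambda\le1$, do not vanish either, and the one with $\lambda=0$ has degree one. This is a contradiction.

Thus $I\le C\eta^2$ on $[-t_0,0)$ for some $e$. By \eqref{sob}, $|F|\le C|t|^{\mu_0}$ on bounded sets of $y$. \qed

\section{Proof of Theorems \ref{thm:NS} and \ref{thm:E}}\label{sec:proof}
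We now work on $[-T,-t_0]$. We write $a\lessapprox b$ if $a\le T^{o(1)}b$ as $n\to\infty$.

\subsection{Estimates for the inviscid solution}
\begin{lem}\label{lem:long}
Assume {\rm(\textbf{H1})--(\textbf{H2})}. For all $k$, for $i=0,1$ and for $t,t'\in[-T,-t_0]$,
\begin{gather}
\|S^i(E-\bE)(t)\|_{H^k}+|t|\,\|S^i(E-\bE)(t)\|_{W^{k,\infty}}\lessapprox1,\label{Elong}\\
\|f(t)\|_{H^k}\lessapprox\|f(t')\|_{H^k}+\Bigl|\int_{t'}^t\|\mathcal Pf\|_{H^k}\Bigr| .\label{linlong}
\end{gather}
\end{lem}

\begin{proof}
By (b), $\int\|\n E\|_{L^\infty}dt\le C\log\log T$. Since $e^n=T^{o(1)}$, the tame energy estimate and (c) give the $H^k$ bound for $i=0$. The $W^{k,\infty}$ bound follows from Sobolev's inequality if $|t|\le Ce^n$. Otherwise it follows from (d) and the inequality
\begin{equation}\label{radial}
|x|\,|g(x)|\le C\|g\|_{H^1}\qquad\text{whenever $|g|$ is radial}.
\end{equation}
The energy estimate for $\mathcal P$ now reads
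\[
\Bigl|\frac d{dt}\|f\|_{H^k}\Bigr|\le C_k\|\n E\|_{L^\infty}\|f\|_{H^k}+T^{o(1)}|t|^{-1}\|f\|_{H^{k-1}}+\|\mathcal Pf\|_{H^k},
\]
where the middle term is absent if $k=0$. Induction on $k$ gives \eqref{linlong}. By scale invariance $\mathcal P(SE)=0$, so the case $i=1$ follows in the same way from (c), (d) and \eqref{linlong}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:E}]
The construction of Section \ref{sec:euler} with $n=\infty$ gives a solution for all $t<0$. Its decay follows from \eqref{inner}, \eqref{layer1}, \eqref{outer} and $R/t-\bar c=O(\omega)$. For finite $n$, interpolation in \eqref{Elong} gives $\|E(-T)-\bE\|_{W^{k,p}}\lessapprox T^{2/p-1}$ for $p\ge2$. In both cases we normalize the density at infinity by \eqref{scaling} with $\lambda=1/\bar c$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:NS}}
Fix $\iota\in(0,1)$ and a large integer $K>8/\iota$, and let $\mathbb X$ be given by Proposition \ref{prop:select}. We first work with
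\[
\eta=T^{-\iota},\qquad\nu=T^{-1-2\iota},\qquad\text{so that }\nu T=\eta^2 .
\]

\smallskip\noindent\textbf{First step: The data.}
For $e\in\mathbb X$ with $|e|\le\eta$, let $f_e$ solve $\mathcal Pf_e=0$ with $f_e(-t_0)=e$. It is smooth, radial and compactly supported. Since $(S+1)\partial=\partial S$ for every derivative $\partial$, we have for any $f$
\begin{equation}\label{comm}
\mathcal P(Sf)=(S+1)\mathcal Pf-B(SE,\n f)-B(f,\n SE).
\end{equation}
Lemma \ref{lem:long} therefore gives $\|f_e\|_{H^k}+\|Sf_e\|_{H^k}\lessapprox\eta$ for all $k$. Let $V=E+f$ be the solution of \eqref{Enu} with $f(-T)=f_e(-T)$.

By Lemma \ref{lem:KS} and \eqref{Elong}, any radial $g$ satisfies
\begin{equation}\label{decay}
|t|\,\|g\|_{L^\infty}\lessapprox\|g\|_{H^2}+\|Sg\|_{H^1}+|t|\,\|\mathcal Pg\|_{H^1}.
\end{equation}
In particular $\|f_e(-T)\|_{L^\infty}\lessapprox\eta/T$. By \eqref{pert} and the Gagliardo--Nirenberg inequalities, as long as $f$ is small in $H^{K+2}$,
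\begin{equation}\label{source}
\|\mathcal Pf\|_{H^K}\lessapprox\|f\|_{L^\infty}\|f\|_{H^{K+1}}+\nu .
\end{equation}
At $t=-T$ we have $Sf=Sf_e+t\mathcal Pf$. Hence $\|Sf(-T)\|_{H^1}\lessapprox\eta$.

\smallskip\noindent\textbf{Second step: Uniform estimates.}
Let
\[
\mathcal N(t)=\sup_{[-T,t]}\bigl(\|f\|_{H^{K+2}}+\|Sf\|_{H^1}\bigr),
\]
and assume that $\mathcal N\le\eta^{1/2}$. Insert \eqref{source} in \eqref{decay} and absorb the quadratic term. We get
\begin{equation}\label{fdecay}
|t|\,\|f\|_{L^\infty}\lessapprox\mathcal N+\eta^2 .
\end{equation}
Interpolating with $\|f\|_{W^{K,\infty}}\le C\mathcal N$ gives $\|f\|_{W^{2,\infty}}\lessapprox\eta^{1/2}|t|^{-1+2/K}$. By the choice of $K$, we have $\int\|f\|_{W^{2,\infty}}dt\le1$ for large $n$.

For $k\le K+2$, integration by parts and the Moser inequalities bound the viscous contribution to $\frac d{dt}\|f\|_{H^k}^2$ by
\[
-c\nu\|\n f_u\|_{H^k}^2+T^{o(1)}\nu\|f\|_{H^k}\bigl(1+\|\n f_u\|_{H^k}\bigr)\le T^{o(1)}\nu\|f\|_{H^k}.
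\]
Consequently
\[
\frac d{dt}\|f\|_{H^k}\le C\bigl(\|\n E\|_{L^\infty}+\|f\|_{W^{2,\infty}}\bigr)\|f\|_{H^k}+T^{o(1)}\bigl(|t|^{-1}\|f\|_{H^{k-1}}+\nu\bigr).
\]
Induction on $k$ gives $\|f\|_{H^{K+2}}\lessapprox\eta$.

Next, by \eqref{comm},
\begin{align*}
\pt Sf+B(V,\n Sf)+B(Sf,\n V)={}&-B(SE,\n f)-B(f,\n SE)\\
&+\nu\bigl(m\Delta Su+(m'Sh-m)\Delta u,\ 0\bigr).
\end{align*}
The term $\nu m\Delta Sf_u$ is dissipative and is treated as above. By \eqref{Elong}, the rest of the right-hand side has $H^1$ norm $\lessapprox\eta/|t|+\nu$. The $L^2$ estimate, followed by the $H^1$ estimate, gives $\|Sf\|_{H^1}\lessapprox\eta$.

Hence $\mathcal N\lessapprox\eta$, which improves our assumption. So $V$ is smooth on $[-T,-t_0]$.

\smallskip\noindent\textbf{Third step: Blow-up.}
Put $\Psi(e)=f(-t_0)$, which is continuous in $H^K$. Apply \eqref{linlong} to $f-f_e$, and use \eqref{source} and \eqref{fdecay}. We obtain
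\[
\|\Psi(e)-e\|_{H^K}\lessapprox\int_{-T}^{-t_0}\Bigl(\frac{\eta^2}{|t|}+\nu\Bigr)dt\lessapprox\eta^2 .
\]
For large $n$, Proposition \ref{prop:select} applies. It provides $e$ such that $V$ is smooth on $[-T,0)$ and implodes at $t=0$ with profile $\cV$.

\smallskip\noindent\textbf{Last step: Rescaling.}
The perturbation $V(-T)-\bE$ belongs to $C_c^\infty$. It is $\lessapprox1$ in every $H^k$ and $\lessapprox T^{-1}$ in $L^\infty$. By interpolation it is $\lessapprox T^{-1}$ in every $W^{k,\infty}$, and so
\[
\|V(-T)-\bE\|_{W^{k,p}}\lessapprox T^{2/p-1}\qquad(k\ge0,\ 2\le p\le\infty).
\]
The same bounds hold in the variables $(\rho,u)$, and in $\dot B^s_{p,1}$ for $s>0$.

Apply \eqref{scaling} with $\lambda=1/\bar c$, and choose $L\simeq T^{1+2\iota}$ so that the viscosity takes the prescribed value. After a translation in time we get an imploding solution of \eqref{NS} with density $1$ at infinity. Its data satisfy
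\[
\|(\rho_0-1,u_0)\|_{\dot B^s_{p,1}}\lessapprox L^{3/p-s}\,T^{2/p-1}\le CT^{5/p-1-s+3\iota}\qquad(s>0).
\]
The same bound holds for the $L^p$ norms of the derivatives of any integer order $s\ge0$. It remains to take $\iota=1/j$, and then $n=n_j$ so large that the factors $T^{o(1)}$ for $k\le j$ are at most $T^{1/j}$. This gives (1), (2) and (3). \qed

\appendix
\section{The phase portrait}\label{app:ode}
System \eqref{planar} is classical, and the orbit joining the axis to the sonic point is constructed in \cite{MRRS1,BCG}. We need uniformity as $\kappa\to0$ and information on other orbits, so we give the proofs. We have
\[
\xi z'=\mathcal G/d_-,\qquad\mathcal G:=z(1+\sigma-v)-2\sigma v,\qquad\mathcal G(P)=2\sigma_sg_s .
\]
In the time $\varsigma$ defined by $d\log\xi=d_+\,d\varsigma$, System \eqref{planar} is the flow of the field
\[
\mathcal X=(q_+-wd_+,\ d_+\mathcal G/d_-).
\]
Its Jacobian at $P$ has determinant $g_s\Delta_s>0$ and trace $\kappa-\alpha w_s-k_+w_s+k_-g_s<0$. So $P(\kappa)$ is a hyperbolic sink for every $\kappa\in[0,\kappa_0]$.

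We use the following observation repeatedly. Where $q_+=0$ we have $q_-=-2\kappa v$. So, by \eqref{Ric}, a stationary solution with $\kappa>0$ satisfies
\begin{equation}\label{cross}
q_+=0,\ \ v>0,\ \ z>0,\ \ d_-<0\quad\Longrightarrow\quad Z'>0\ \text{ and }\ \Phi>0 .
\end{equation}
If moreover $d_+\ne0$, then $A=0$ and $D_+A'=\xi\Phi>0$.

\begin{proof}[Proof of Lemma \ref{lem:in}]
Consider $\xi X'=\mathcal F(\kappa,\xi,X)$ with $X(0)=(1/\alpha,1/\alpha)$. The substitution and the integral equation used for Lemma \ref{lem:axis}, now without $\tau$, give by contraction a unique smooth local solution. It is smooth in $\kappa$, constant for $\kappa=0$, and satisfies $W'(0)=U'(0)=\kappa/(3\alpha)$.

Let $\kappa>0$. Since $v_s>\kappa/(2\alpha)$, the orbit starts in
\[
\Omega=\{0<v<v_s,\ d_+>0,\ q_+>0\}.
\]
In $\Omega$ we have $\sigma>\sigma_s$, $z>z_s$ and $-2\sigma<d_-<0$. The orbit cannot leave $\Omega$, for the following reasons.
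\begin{itemize}
\item On $v=v_s$ with $\sigma>\sigma_s$, we have $q_+<0$.
\item On $v=0$ with $d_+>0$, we have $2U'=q_+/d_+-q_-/d_->0$.
\item On $q_+=0$ with $d_+>0$, we have $A'>0$ by \eqref{cross}.
\item On $d_+=0$ with $v<v_s$, we have $\mathcal Xd_+=k_+q_+>0$.
\end{itemize}
The function $\mathcal G/\sigma=(1/\alpha-v/\sigma)(1+\sigma-v)-2v$ increases with $\sigma$ and decreases with $v$ in $\{0\le v\le v_s,\ \sigma\ge\sigma_s\}$. Hence $\xi z'\le-g_s$ in $\Omega$. It follows that the orbit is bounded as $\varsigma\to\infty$ and that $\int^\infty d_+\,d\varsigma<\infty$. Its limit set is an invariant subset of $\overline\Omega\cap\{d_+=0\}$, so it is $\{P\}$. For $\kappa=0$ the convergence to $P(0)$ is explicit.

Since the sinks are hyperbolic, $(w,z)-P(\kappa)$ and its $\kappa$-derivatives decay exponentially in $\varsigma$, uniformly on $[0,\kappa_0]$. Thus the limiting value of $\xi$ is smooth in $\kappa$, and a dilation makes it equal to $1$. This defines $X_\kappa$. As a function of $(\varsigma,\kappa)$, the difference $X_\kappa-P(\kappa)$ vanishes at $\kappa=0$, and its $\kappa$-derivative is $O(e^{-c\varsigma})$. So it is $O(\kappa e^{-c\varsigma})$, which gives the stated limit.

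The upper bound on $W_\kappa'$ follows from \eqref{Ric}, since $D_+>0$ and $Z'$ is bounded. For the lower bound, we know that $W_\kappa'>0$ when $\kappa>0$. Let a dot denote $\partial_\kappa$ at $\kappa=0$, and put $\mathsf q=1/\alpha-2\dot U/\xi$. Then
\[
(1-\xi)\dot W'=\mathsf q,\qquad(1-\xi^2)\dot U'=\mathsf q,\qquad\mathsf q(0)=1/(3\alpha).
\]
At a first zero of $\mathsf q$ we would have $\mathsf q'=2\dot U/\xi^2>0$, which is impossible. So $\dot W'>0$ on $[0,1)$, and the lower bound follows by compactness.

By uniqueness at the axis, a dilate of $X_*$ equals $X_{\kappa_0}$ on $[0,1)$. It is smooth at $\xi=1$, where $A\ge0$ and $D_+=0$. By \eqref{Ric} and \eqref{cross}, $A(1)\ne0$. Since $z'(1)=-g_s\ne0$, we can write $W'=a_0(z)>0$ near $\xi=1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:out}]
Near the origin, \eqref{planar} reads $\xi(w,z)'=-(w,z)/\beta+O(|(w,z)|^2)$. So the origin is a sink, which gives openness. With $\zeta=\xi^{-1/\beta}=t/r^{1/\beta}$, the function $(w,z)/\zeta$ solves an equation in $\zeta$ which is regular at $\zeta=0$ and leaves $\{\sigma/\zeta=0\}$ invariant. Since $(h+u,h-u)=r^{1-1/\beta}(w,z)/\zeta$, this proves (1).

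Part (2) follows from the implicit function theorem and \eqref{signs}. Indeed $\partial_w(q_+-ad_+)<0$ near $P$, and the derivative of $d_+$ along the graph at $z_s$ is $\Delta_s/(\alpha w_s-\kappa+ak_+)$. Note also that $\psi$ increases with $a$ when $z<z_s$. We prove (3) in two steps.

\smallskip\noindent\textbf{Step 1: States with $q_+=0$, $d_+<0$ and $w\ge z>0$ are escaping.}
For $\kappa=0$ the solution $X$ is constant. Let $\kappa>0$, and follow the orbit as long as $d_+<0$. We keep $\sigma>0$, since $\{\sigma=0\}$ is invariant. We keep $z>0$, since $Z'>0$ at $z=0$.

By \eqref{cross}, the orbit cannot enter $\{v>0,\ q_+<0\}$. So $W'\le0$ when $v\ge0$. When $v\le0$ we have $q_->0$, hence $Z'<0$. Thus $\max(W,Z)$ does not increase, and $X$ is bounded.

It remains to see that the orbit stays away from $d_+=0$. Consider a possible limit point on this line. There $\sigma>0$, so $Z'$ is bounded nearby. If $v\le0$, then $q_+=\kappa\sigma/\alpha+|v|(2\sigma-\kappa)>0$, because $\sigma\ge\beta>\kappa/2$. So there are two cases. Either $q_+>0$, and $W'$ is large and negative nearby. Or $q_+=0$ and $v>0$, and then $W'\le0<Z'$ nearby. In both cases
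\[
D_+'=k_+W'-k_-Z'-\beta<0 ,
\]
so $D_+$ cannot approach $0$ from below. Hence the orbit is global and $(w,z)=O(1/\xi)$.

This proves (3) for $a=0$. The range $0\le a\le\theta\kappa$ follows by openness and compactness.

\smallskip\noindent\textbf{Step 2: The case $\kappa=\kappa_0$.}
By (\textbf{H2}), $D_+'<0$ along $X_*$, so $d_+<0$ for $\xi>1$. For $v,\sigma>0$, the condition $q_+<0$ means $1/\sigma+1/(\alpha v)<2/\kappa$. Hence
\[
\mathcal K=\{v>0,\ \sigma>0,\ q_+<0,\ d_+<0\}
\]
is a bounded convex set. Since $W'(1)>0$ and $W(\infty)=0$, the orbit of $X_*$ enters $\mathcal K$ at $P$ and first leaves it at a point $P_1$ of the hyperbola $q_+=0$.

Let $\mathcal R\subset\overline{\mathcal K}$ be the closed Jordan domain bounded by this piece of orbit and by the arc $PP_1$ of the hyperbola. We have $d_+<0$ in $\mathcal R\setminus\{P\}$. We also have $z>0$ on the arc, because $z>0$ at its ends and $v/\sigma$ is monotone along it. By \eqref{cross}, orbits cross the arc outward as $\xi$ increases. So $\mathcal R$ is forward invariant under $\mathcal X$, along which $\xi$ decreases.

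The only zero of $\mathcal X$ with $\sigma>0$ and $d_+\ne0$ is given by
\[
v=\frac1{1+3\alpha},\qquad\sigma^2=\alpha v(1-v).
\]
It is nondegenerate, since these two curves meet transversally, and it does not lie on $\partial\mathcal R$. By the Lefschetz formula, the indices of the zeros in the invariant disc $\mathcal R$ add up to $1$. The sink $P$ has index $1$, so $\mathcal R$ contains no other zero, and therefore no closed orbit.

By the Poincar\'e--Bendixson theorem, every orbit in $\mathcal R\setminus\{P\}$ reaches the hyperbola as $\xi$ increases. It is then escaping by Step 1. Finally, for small $\delta$ and $0\le a\le a_0(z)$, the point $(\psi(\kappa_0,a,z),z)$ lies between the two arcs, hence in $\mathcal R\setminus\{P\}$.
\end{proof}

\section{A decay inequality}
The following is a radial, first-order version of an inequality of Klainerman and Sideris \cite{KS}.

\begin{lem}\label{lem:KS}
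Let $\mathcal P_0f=\pt f+B(\bE,\n f)$. For radial $f$ and $|t|\ge t_0$,
\[
|t|\,\|f\|_{L^\infty}\le C\bigl(\|f\|_{H^2}+\|Sf\|_{H^1}+|t|\,\|\mathcal P_0f\|_{H^1}\bigr).
\]
\end{lem}

\begin{proof}
Let $\lambda>0$ be a small constant. For $\lambda|t|\le1$ we use Sobolev's inequality, and for $|x|\ge\lambda|t|$ we use \eqref{radial}. In the remaining case, put $\varphi=\chi(|x|/(\lambda|t|)-1)$ and $g=\varphi f$. Then
\[
tB(\bE,\n g)=x\cdot\n g+\varphi\,(t\mathcal P_0f-Sf)+g_1,\qquad\|g_1\|_{H^1}\le C_\lambda\|f\|_{H^1}.
\]
The velocity component of $g$ is curl-free, so $\|B(\bE,\n g)\|_{H^1}=\bar c\,\|\n g\|_{H^1}$. The term $\|x\cdot\n g\|_{H^1}\le C\lambda|t|\,\|\n g\|_{H^1}$ is absorbed if $\lambda$ is small. We conclude with the three-dimensional inequality $\|g\|_{L^\infty}\le C\|\n g\|_{H^1}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ASY} L. Abbrescia, J. Speck and D. Yu. Two global stability theorems for small-data 3D compressible Euler solutions. arXiv:2609.08158.
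\bibitem{Ad} J.-P. Adogbo. Global existence for viscous systems of conservation laws in $L^p$ framework. arXiv:2610.03011.
\bibitem{AD} J.-P. Adogbo and R. Danchin. Global existence for multi-dimensional partially diffusive systems. \emph{J. Differential Equations}, 445:113596, 2025.
\bibitem{Br} Ph. Brenner. The Cauchy problem for symmetric hyperbolic systems in $L_p$. \emph{Math. Scand.}, 19:27--37, 1966.
\bibitem{BCG} T. Buckmaster, G. Cao-Labora and J. G\'omez-Serrano. Smooth imploding solutions for 3D compressible fluids. arXiv:2208.09445.
\bibitem{CGSS} G. Cao-Labora, J. G\'omez-Serrano, J. Shi and G. Staffilani. Non-radial implosion for compressible Euler and Navier--Stokes in $\mathbb T^3$ and $\mathbb R^3$. arXiv:2310.05325.
\bibitem{CD} F. Charve and R. Danchin. A global existence result for the compressible Navier--Stokes equations in the critical $L^p$ framework. \emph{Arch. Ration. Mech. Anal.}, 198:233--271, 2010.
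\bibitem{CMZ} Q. Chen, C. Miao and Z. Zhang. Global well-posedness for compressible Navier--Stokes equations with highly oscillating initial velocity. \emph{Comm. Pure Appl. Math.}, 63:1173--1224, 2010.
\bibitem{CG} R. Chen and Z. Guo. Heat-wave semigroup estimates and the compressible Navier--Stokes equations. arXiv:2611.22127.
\bibitem{CRS} S. Cicortas, I. Rodnianski and E. Sandine. Instability of self-similar implosions for the compressible Euler equations. arXiv:2611.07762.
\bibitem{CT} J.-M. Coron and E. Tr\'elat. Global steady-state controllability of one-dimensional semilinear heat equations. \emph{SIAM J. Control Optim.}, 43:549--569, 2004.
\bibitem{Da} R. Danchin. Global existence in critical spaces for compressible Navier--Stokes equations. \emph{Invent. Math.}, 141:579--614, 2000.
\bibitem{GH} Y. Gu and X. Huang. Implosion for the three-dimensional full compressible Navier--Stokes equations. arXiv:2612.07259.
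\bibitem{GSY} Z. Guo, Z. Song and M. Yang. Global well-posedness for the 3D compressible Navier--Stokes equations in optimal Besov space. arXiv:2509.17005.
\bibitem{Ha} B. Haspot. Existence of global strong solutions in critical spaces for barotropic viscous fluids. \emph{Arch. Ration. Mech. Anal.}, 202:427--460, 2011.
\bibitem{HZ} D. Hoff and K. Zumbrun. Multi-dimensional diffusion waves for the Navier--Stokes equations of compressible flow. \emph{Indiana Univ. Math. J.}, 44:603--676, 1995.
\bibitem{Ka} S. Kawashima. \emph{Systems of a hyperbolic-parabolic composite type, with applications to the equations of magnetohydrodynamics}. PhD thesis, Kyoto University, 1983.
\bibitem{KS} S. Klainerman and T. C. Sideris. On almost global existence for nonrelativistic wave equations in 3D. \emph{Comm. Pure Appl. Math.}, 49:307--321, 1996.
\bibitem{Lax} P. D. Lax. Development of singularities of solutions of nonlinear hyperbolic partial differential equations. \emph{J. Math. Phys.}, 5:611--613, 1964.
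\bibitem{Li} T. Li. \emph{Controllability and Observability for Quasilinear Hyperbolic Systems}. AIMS, 2010.
\bibitem{LY} T. Li and W. Yu. \emph{Boundary Value Problems for Quasilinear Hyperbolic Systems}. Duke University Mathematics Series V, 1985.
\bibitem{MN} A. Matsumura and T. Nishida. The initial value problem for the equations of motion of viscous and heat-conductive gases. \emph{J. Math. Kyoto Univ.}, 20:67--104, 1980.
\bibitem{MRRS1} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel. On the implosion of a compressible fluid I: smooth self-similar inviscid profiles. \emph{Ann. of Math.}, 196:567--778, 2022.
\bibitem{MRRS2} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel. On the implosion of a compressible fluid II: singularity formation. \emph{Ann. of Math.}, 196:779--889, 2022.
\bibitem{Nu} R. D. Nussbaum. The radius of the essential spectrum. \emph{Duke Math. J.}, 37:473--478, 1970.
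\bibitem{SWWZ} F. Shao, S. Wang, D. Wei and Z. Zhang. Blow-up of the 3-D compressible Navier--Stokes equations for monatomic gases. arXiv:2501.15701.
\end{thebibliography}
\end{document}
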